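\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\MMS}{\operatorname{MMS}}
\newcommand{\eps}{\varepsilon}

\title{Five Sixths of the Maximin Share Is Always Attainable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
What fraction of her maximin share (MMS) can be promised to every agent when indivisible goods are divided under additive valuations? The fraction is now known to approach $1$ as the number of agents grows. However, the best guarantee that holds for all numbers of agents is $7/9$, against an impossibility bound of $20/21$.

We prove that a $5/6$-MMS allocation always exists, and that a $(5/6-\eps)$-MMS allocation can be found in time polynomial in the input size and $1/\eps$. The gain over $7/9$ is twice the total gain since the $3/4$ guarantee of 2018. The algorithm is short. Each agent keeps a sorted list of values; the algorithm repeatedly adds two fixed positions of every list and sorts the lists again, and it serves agents with single positions or pairs of positions. The analysis turns any failure into a system of weights that refutes the MMS of the unserved agent.
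\end{abstract}

\newpage

\section{Introduction}

When goods cannot be split, it may be impossible to give each of $n$ agents a $1/n$ fraction of her value for all the goods. The \emph{maximin share} (MMS) of Budish~\cite{Bud11} lowers this demand to one that respects indivisibility: an agent asks only for the value she could ensure by forming $n$ bundles and choosing last. Kurokawa, Procaccia and Wang~\cite{KPW18} showed that even these demands can be incompatible under additive valuations, and that $2/3$ of each demand can always be met. Finding the best constant in place of $2/3$ has since been a central problem in the fair division of indivisible goods.

Progress on this constant has been slow. After further algorithms with ratio $2/3$ or $2/3-\eps$~\cite{AMNS17,BK20}, Ghodsi et al.~\cite{GHSSY18} reached $3/4$ in 2018. The next improvements vanished as $n$ grew~\cite{GT21,AGST23}, until Akrami and Garg~\cite{AG24} obtained $3/4+3/3836$. Heidari, Kaviani, Seddighin and Shahrezaei~\cite{HKSS26} then proved $10/13$, and Huang and Zhou~\cite{HZ25} proved $7/9$, which is the current record. In the other direction, Feige, Sapir and Tauber~\cite{FST21} ruled out any ratio above $39/40$, and Ezra and Garbuz~\cite{EG26} ruled out any ratio above $20/21$.

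The behavior for many agents is better understood. Ezra and Garbuz~\cite{EG26} showed that a relative loss of $\Omega((\log n)^{-2})$ is unavoidable, and Feige and Grinberg~\cite{FG26b} raised this to $\Omega(1/\log n)$. Feige and Grinberg~\cite{FG26a} and, independently, Lin et al.~\cite{LLTWZ26} proved that the loss tends to zero. These existence results need $n$ to be large, and they leave the original question untouched:
\begin{quote}
\emph{What fraction of the MMS can be guaranteed in every additive instance?}
\end{quote}
In this paper, we close nearly a third of the gap between $7/9$ and $20/21$.

\subsection{Model}

There are $n$ agents and a set $G$ of $m$ indivisible goods. Agent $i$ has a value $v_i(g)\ge0$ for each good $g$, and her value for a bundle $S\subseteq G$ is $v_i(S)=\sum_{g\in S}v_i(g)$. An allocation is a partition $(B_1,\ldots,B_n)$ of $G$ in which agent $i$ receives $B_i$.

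\paragraph{Maximin share.}
The maximin share of agent $i$ is
\[
\MMS_i=\max_{(P_1,\ldots,P_n)}\ \min_{1\le t\le n}v_i(P_t),
\]
where the maximum is over all partitions of $G$ into $n$ possibly empty bundles.

\paragraph{MMS approximation.}
An allocation is \emph{$\alpha$-MMS} if $v_i(B_i)\ge\alpha\MMS_i$ for all $i$. As in~\cite{EG26}, we write $\alpha^{\mathrm{MMS}}$ for the largest $\alpha$ such that every additive instance, with any numbers of agents and goods, has an $\alpha$-MMS allocation.

\subsection{Our Contribution}

\paragraph{An improved universal guarantee.}
Our main result is the following.

\begin{theorem}\label{thm:main}
Every additive goods instance has a $5/6$-MMS allocation. Consequently,
\[
\frac56\le\alpha^{\mathrm{MMS}}\le\frac{20}{21},
\]
where the upper bound is that of~\cite{EG26}.
\end{theorem}

Besides improving on $7/9$, Theorem~\ref{thm:main} improves on the ratio $4/5$ that was known for four agents~\cite{GHSSY18} and for two types of agents~\cite{SG25}. The proof uses no computer search.

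\paragraph{Efficient computation.}
If the MMS values are given, our algorithm finds a $5/6$-MMS allocation in polynomial time. These values are NP-hard to compute, but they can be avoided at an arbitrarily small loss.

\begin{theorem}\label{thm:compute}
For every $\eps\in(0,5/6)$, a $(5/6-\eps)$-MMS allocation can be computed with a number of arithmetic operations and comparisons that is polynomial in $n$, $m$ and $1/\eps$.
\end{theorem}

We do not know whether the loss of $\eps$ can be removed. The ratio $5/6$ is tight for our algorithm, and the exact value of $\alpha^{\mathrm{MMS}}$ remains open.

\paragraph{Technique.}
It is standard to begin by assuming that all agents rank the goods in the same order. We apply this reduction again and again. After two goods have been merged, the agents may disagree on the rank of the merged good, and a new application of the reduction removes the disagreement. In effect, each agent builds her own bundles, guided by her own values, and the real goods are assigned only at the end. For the analysis, we show that an agent who is left unserved could reweight the goods so that each of her MMS bundles is heavy while the total weight is too small.

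\subsection{Further Related Work}

\paragraph{Ideas that we build on.}
The reduction to a common order is due to Bouveret and Lema\^itre~\cite{BL16}; see also~\cite{BK20}. Pairing the $j$th good with the $(2n+1-j)$th is how Garg and Taki~\cite{GT21} initialize their bags. Our first phase, which completes a good with the least valuable partner that suffices, is close to the pair rule of Huang and Zhou~\cite{HZ25}. We also follow them in proving a guarantee for each agent separately and then searching over thresholds. Repeated merging and sorting is familiar from problems with a single valuation, such as the LPT rule for machine covering~\cite{DFL82} and the differencing method~\cite{KK82}. Our weights belong to the tradition of weighting arguments and dual feasible functions in bin packing~\cite{JDUGG74,FS01}. The calibration functions of~\cite{HKSS26} play a related role for the MMS.

\paragraph{Restricted instances and chores.}
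For three agents the ratio $11/12$ is attainable~\cite{FN22}. For large $n$, exact MMS allocations are guaranteed up to a threshold of $n+\Theta(\log n)$ goods~\cite{Fei26,EG26}. For chores, which we do not treat, the universal factor is known to lie between $31/30$~\cite{EG26} and $13/11$~\cite{HS23}.

\subsection{Preliminaries}

We use the reduction to a common order in the following form. Its short proof is recalled in the appendix.

\begin{lemma}[\cite{BL16}]\label{lem:order}
Let additive valuations be given on a finite set of objects, and let $x_{i,1}\ge x_{i,2}\ge\cdots$ be agent $i$'s values for the objects, sorted in her own order. Given pairwise disjoint sets of positions $J_i$, one can efficiently find pairwise disjoint sets of objects $B_i$ such that $v_i(B_i)\ge\sum_{j\in J_i}x_{i,j}$ for every $i$.
\end{lemma}

We write $[j]=\{1,\ldots,j\}$ and $t^+=\max\{t,0\}$.

\section{The Algorithm}\label{sec:alg}

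\subsection{Description of the Algorithm}

The input includes a threshold $\tau_i>0$ for each agent $i$. By adding goods of value zero, we assume that $m\ge2n$. Initially all agents are \emph{active}, and $k$ always denotes the current number of active agents. Each active agent holds a nonincreasing list of numbers, which initially consists of her values for the goods. All lists have the same length.

A set $J$ of positions is \emph{acceptable} to agent $i$ if her entries in these positions sum to at least $\tau_i$. The algorithm uses two operations.
\begin{itemize}
\item \emph{Serving $J$.} Choose an active agent to whom $J$ is acceptable, make her inactive, and delete the positions $J$ from all lists.
\item \emph{Merging.} In every list, replace the entries in positions $2k$ and $2k+1$ by their sum, and sort the list again.
\end{itemize}
For $j\in[k]$, the $j$th \emph{folded pair} is $\{j,2k+1-j\}$. Below, ``acceptable'' means acceptable to some active agent, and the algorithm stops at once if $k=0$.

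\paragraph{Phase 1.}
Repeat the following until neither rule applies.
\begin{enumerate}
\item If $\{1\}$ is acceptable, serve it.
\item Otherwise, if a folded pair $\{j,2k+1-j\}$ is acceptable, take the largest $h$ for which $\{j,h\}$ is acceptable, and serve $\{j,h\}$.
\end{enumerate}

\paragraph{Phase 2.}
While the lists have more than $2k$ entries, perform a \emph{round}: merge once, and then serve acceptable folded pairs until none is left.

\medskip
The lists never have fewer than $2k$ entries. Serving a folded pair leaves the other folded pairs intact and does not affect the entries beyond them.

\begin{lemma}\label{lem:realize}
From a run of the algorithm, one can efficiently construct an allocation in which every served agent $i$ has value at least $\tau_i$.
\end{lemma}

\begin{proof}
We show by backward induction that, at every moment, the agents who are served later can be given pairwise disjoint acceptable sets of current positions. This is trivial at the end, and a serving step is undone by reinserting the deleted positions and giving them to the served agent.

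To undo a merge, regard the positions before the merge as objects, with positions $2k$ and $2k+1$ forming a single object. The lists after the merge are exactly the agents' sorted values for these objects. Lemma~\ref{lem:order} therefore converts disjoint acceptable sets of new positions into disjoint acceptable sets of old positions.

A last application of Lemma~\ref{lem:order} converts the initial positions into goods. Leftover goods are assigned arbitrarily.
\end{proof}

Both theorems follow from the next statement, which is proved in Sections~\ref{sec:necessary} and~\ref{sec:cert}.

\begin{proposition}\label{prop:main}
Every agent $i$ with $\tau_i\le\frac56\MMS_i$ is served, whatever the thresholds of the other agents.
\end{proposition}

\paragraph{Intuition of the algorithm.}
If we always merged positions $k$ and $k+1$, each agent would be running the LPT rule on her own values: the next good joins the lightest of $k$ bundles. That rule commits to its bundles too early. Our algorithm maintains $2k$ \emph{halves} of bundles, adds the next good to the lightest half, and pairs the halves anew after every step. The value of the added good is thus spread over many pairs. One pair can receive most of it only if there is a wide gap in the sorted list of halves.

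Scale the threshold to $5$ and the MMS to $6$. If every bundle that leaves is worth at most $6$, enough value remains. A bundle worth more than $6$ reveals a wide gap, and the goods just above the gap are then worth more than they can contribute to the MMS partition. We discount these goods and repeat the count with the discounted values.

\section{Necessary Conditions for an Unserved Agent}\label{sec:necessary}

Suppose that Proposition~\ref{prop:main} fails, and fix an agent who violates it. Rescale her values so that her threshold is $5$. Her MMS is then at least $6$. From now on, all values are hers.

We identify the initial entries of her list with goods. A merge creates a \emph{compound}, the union of the two sets of goods involved. This is only bookkeeping for her own list. We use the same symbol for an entry and for its value, and we say that entries are \emph{removed} when their positions are served to another agent.

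\subsection{The Structure of a Round}

In Phase~2, we call the first $2k$ entries \emph{halves}. A \emph{pair} means a folded pair; it has an \emph{upper} and a \emph{lower} half. A \emph{state} is the situation at the start of a round, or the final situation. The \emph{base} of a state, and of the round it starts, is its lowest half. Its \emph{piece} is the good in position $2k+1$; the piece of the final state is $0$. Ties are broken so that a new compound is a half and the other entries keep their order.

\begin{lemma}\label{lem:round}
Consider a state with halves $x_1\ge\cdots\ge x_{2k}=\ell$ and piece $y$. If it starts a round, let $x'_1\ge\cdots\ge x'_{2k}$ be the halves just after the merge.
\begin{enumerate}
\item[(a)] Every pair of the state is worth less than $5$. Hence $y\le\ell<5/2$, and every half is worth less than $5-\ell$. From one state to the next, the base does not decrease and the piece does not increase.
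\item[(b)] We have $x_j\le x'_j$ for all $j$, and $x'_j\le x_{j-1}$ for $j\ge2$. Halves worth more than $\ell+y$ keep their positions. After the merge every pair is worth less than $5+y$, and all pairs worth at least $5$ are removed in this round.
\item[(c)] If $y\ge5-2\ell$, then the new compound is $x'_1$, the first pair is removed, and its lower half is at most the base of the next state.
\end{enumerate}
\end{lemma}

\begin{proof}
Our agent is always active, so no pair of a state is acceptable to her. A merge raises the lowest half by $y$ and moves it up, shifting the halves that it passes down by one position. Thus no position loses value, and the total gain is $y$. This gives (a) and (b). In (c), the compound is worth $\ell+y\ge5-\ell>x_1$. It is paired with the lowest remaining half, which is worth at least $\ell$.
\end{proof}

A round as in (c) is a \emph{top round}, and its first pair is its \emph{top pair}. Every state that does not start a top round, including the final state, satisfies $y<5-2\ell$.

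Let $H\ge q$ and $H+q\ge5$. A state is \emph{$(H,q)$-split} if each of its pairs is either \emph{outer}, meaning that its upper half is at least $H$, or \emph{inner}, meaning that its lower half is at least $q$. No pair of a state can be both.

\begin{lemma}\label{lem:sweep}
If the halves $H\ge q$ form a pair just after a merge and $H+q\ge5$, then the next state is $(H,q)$-split. Moreover, if an $(H,q)$-split state has an outer pair and its base $\ell$ and piece $y$ satisfy $\ell+y\ge5-H$, then the next state is $(H,q)$-split as well.
\end{lemma}

\begin{proof}
In the first statement, the pairs before the given pair have upper half at least $H$, and those after it have lower half at least $q$.

For the second, let the outer pairs be the first $r\ge1$ pairs. Their $r$ lower halves are below $5-H\le q$, and all other halves are at least $q$. After the merge, only $r-1$ halves are below $5-H$, at most $r$ are below $q$, and the first $r$ are at least $H$. So the first $r-1$ pairs are outer, pair $r$ is worth at least $5$ and is removed, and all later pairs are inner.
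\end{proof}

Starting from an $(H,q)$-split state, follow the rounds as long as the second statement applies. We call these rounds the \emph{sweep}. During the sweep, all bases are below $5-H$ and all new compounds are worth at least $5-H$. The sweep ends at an $(H,q)$-split state that either has no outer pair, or has an outer pair and satisfies $y<5-H-\ell$.

\subsection{Weight Functions}

A \emph{package} $(s,c)$ covers length $s>0$ at cost $c>0$. Given a family of packages, let $f(x)$ be the infimum cost of covering length $x$, where packages may be repeated and any remaining length is paid for at unit rate. That is,
\[
f(x)=\inf\Bigl\{\sum_t c_t+\Bigl(x-\sum_t s_t\Bigr)^{+}\Bigr\}
\]
over finite sequences of packages $(s_t,c_t)$. The function $f$ is nondecreasing and subadditive, and $f(x)\le x$. If the family consists of one package $(s,\rho)$ with $\rho\le s$, then
\begin{equation}\label{eq:single}
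f(rs)\le r\rho\quad\text{and}\quad f(rs+\rho)=(r+1)\rho\qquad(r=0,1,2,\ldots).
\end{equation}

A \emph{weight function} is specified by a family of packages and a \emph{quota} $Q$ with $0<Q\le f(6)$. It is
\[
w(x)=\begin{cases}
\min\{f(x),Q/2\}&0\le x\le3,\\
Q-w(6-x)&3<x\le6,\\
Q&x>6.
\end{cases}
\]
A good of value $x$ has weight $w(x)$. The weight of a set of goods, and in particular of a compound, is the sum of the weights of its goods. Its \emph{saving} is its value minus its weight.

\begin{lemma}\label{lem:weights}
Every weight function has the following properties.
\begin{enumerate}
\item[(a)] It is nondecreasing, $w\le f$, and $w(x+t)\le w(x)+t$. Thus the saving of a good is nonnegative and nondecreasing in its value.
\item[(b)] A good worth at most $3$ weighs at most $Q/2$. Two goods worth at most $6$ in total weigh at most $Q$ in total.
\item[(c)] If $a\le2b$, then $w(a)\le2w(b)$.
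\item[(d)] Every set of goods worth at least $6$ weighs at least $Q$.
\end{enumerate}
\end{lemma}

We defer the routine proof to the appendix.

\subsection{The Effect of Phase 1}

Suppose that Phase~1 removes two goods $a\ge b$ by its second rule. We call $(a,b)$ \emph{exceptional} if $a+b>6$ and $a>2b$.

\begin{lemma}\label{lem:phase1}
Let $w$ be a weight function under which every exceptional $(a,b)$ weighs at most $Q$. If $k$ agents are active at the end of Phase~1, then the goods left at that time weigh at least $kQ$.
\end{lemma}

\begin{proof}
We maintain a partition of the remaining goods into $k$ bundles of weight at least $Q$. Initially, an MMS partition works by Lemma~\ref{lem:weights}(d). Whenever we dissolve a bundle, its unused goods are added to any other bundle.

If a single good is removed, dissolve its bundle. If two goods of total weight at most $Q$ are removed, dissolve their bundle if they share one, and otherwise unite their two bundles.

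It remains to treat the removal of positions $j$ and $h\ge2k+1-j$, with values $a\le2b$. Some bundle $P$ contains either two goods of $[h]$, one of which is in $[j]$, or three goods of $[h]$. Indeed, otherwise exactly $j$ bundles meet $[j]$, each of them contains only one good of $[h]$, and $h\le j+2(k-j)=2k-j$.

Dissolve $P$, and use its goods to replace whichever of $j$ and $h$ lie in other bundles. In the first case, each can be replaced by a good that is at least as valuable. If only the second case holds, one of the three goods is $h$ or replaces it, and the other two replace $j$. They weigh at least $2w(b)\ge w(a)$.
\end{proof}

\begin{lemma}\label{lem:exceptional}
Let $(a,b)$ be exceptional. Then $4<a<5$ and $1<b<5/2$. Every good left after Phase~1 is worth at least $b$ or less than $5-a$. In the first state, every pair has upper half greater than $4$ or lower half at least $b$.
\end{lemma}

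\begin{proof}
The first rule did not apply, so $a<5$, and the other bounds follow from $a+b>6$ and $a>2b$. Let $j,h$ be the positions of $a,b$. By the maximality of $h$, all goods after position $h$ were worth less than $5-a$.

Just before this removal, the first $j$ folded pairs had upper entry at least $a$, and the others had lower entry at least $b$. After any step of Phase~1, the first $2k-2$ entries are, position by position, at least those obtained by deleting one folded pair from the former first $2k$ entries. Hence the last property persists.
\end{proof}

\subsection{Certificates}

A \emph{certificate} consists of a weight function and a state $T$, with piece $z$, such that:
\begin{enumerate}
\item[(C1)] every exceptional $(a,b)$ weighs at most $Q$;
\item[(C2)] every pair removed in Phase~2 before $T$ weighs at most $Q$;
\item[(C3)] every pair of $T$ has saving at least $5+z-Q$.
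\end{enumerate}

\begin{proposition}\label{prop:nocert}
There is no certificate.
\end{proposition}

\begin{proof}
Suppose that there is one, and let $T$ have $k$ pairs. The goods present at $T$ end up in $k$ pairs, each of which is removed later or belongs to the final state. By Lemma~\ref{lem:round}, each of these is worth less than $5+z$. So the goods present at $T$ are worth less than $k(5+z)$, and by (C3) they weigh less than $kQ$. Together with (C2), this shows that the goods left after Phase~1 weigh less than $Q$ per agent then active. By (C1), this contradicts Lemma~\ref{lem:phase1}.
\end{proof}

We will always verify (C1) as follows.

\begin{lemma}\label{lem:C1}
Let $b^*$ be the largest $b$ in an exceptional $(a,b)$, or the value of any good left after Phase~1 that is worth more than $1$. Let $z^*$ be $0$, or the value of any good left after Phase~1 that is worth at most $1$. If $f(b^*)\le\rho\le f(1+z^*)$ and $Q\ge2\rho$, then \textup{(C1)} holds.
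\end{lemma}

\begin{proof}
For an exceptional $(a,b)$, Lemma~\ref{lem:exceptional} gives $b\le b^*$ and $1+z^*<6-a<2$. Therefore $w(b)\le\rho$ and $w(a)=Q-w(6-a)\le Q-\rho$.
\end{proof}

\section{Constructing a Certificate}\label{sec:cert}

A pair removed in Phase~2 is \emph{wasteful} if it is worth more than $6$. By Lemma~\ref{lem:round}(b), the piece of its round exceeds $1$. All halves and pieces up to that round then consist of goods worth more than $1$. We construct a certificate in each of three exhaustive cases.

\subsection{No Pair Is Wasteful}

\begin{lemma}\label{lem:case1}
If no pair is wasteful, then there is a certificate.
\end{lemma}

\begin{proof}
If nothing is exceptional, take no packages, $Q=6$, and the final state.

Otherwise, let $b$ be the largest second value of an exceptional $(a,b)$. Let $z^*$ be the largest value below $b$ of a good left after Phase~1, or $0$ if there is none, and put $\rho=1+z^*$. By Lemma~\ref{lem:exceptional}, $z^*<1$ and $\rho<6-a<b$. Let $T$ be the first state whose piece is below $b$, and hence at most $z^*$.

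If any round precedes $T$, then all halves up to $T$ consist of goods worth at least $b$. If none does, we use the last statement of Lemma~\ref{lem:exceptional}. In either case, each pair of $T$ contains two goods worth at least $b$, or a good worth more than $4$.

\paragraph{The weights.}
If $b>2$, take the package $(b,\rho)$ and $Q=\min\{3\rho,\,2\rho+6-2b\}$. Then $Q\le f(6)$.

If $b\le2$, put $\lambda=\max\{2/3,\rho/b\}\le1$. Take the packages $(x,\rho+\lambda(x-b))$ for all $x\ge b$, and $Q=3\rho+\lambda(6-3b)$. Covering length $6$ with $j$ packages costs at least $j\rho+\lambda(6-jb)^+$. The expression $j\rho+\lambda(6-jb)$ is nonincreasing in $j$, because $\lambda b\ge\rho$. So the cost is at least $Q$ when $j\le3$, and for all $j$ when $\lambda=\rho/b$. In the remaining case we have $j\ge4$, $\lambda=2/3$ and $b\ge3/2$, so $Q=3\rho+4-2b\le4\rho$. Again $Q\le f(6)$.

For either range of $b$, we have
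\[
f(b)\le\rho,\qquad f(x)\ge\min\{x,\rho\},\qquad Q\ge2\rho,\qquad Q\ge3\rho+4-2b.
\]

\paragraph{Verification.}
Lemma~\ref{lem:C1} gives (C1). A pair removed before $T$ is worth at most $6$. If it has two goods, it weighs at most $Q$. If it has $j\ge3$ goods, then $b\le2$, and it weighs at most $j\rho+\lambda(6-jb)\le Q$. This is (C2).

For (C3), two goods worth at least $b$ save at least $2(b-\rho)\ge4+\rho-Q=5+z^*-Q$. A good $p$ with $4<p<5$ saves
\[
p-Q+w(6-p)\ge p-Q+\min\{6-p,\rho\}\ge5+z^*-Q.\qedhere
\]
\end{proof}

\subsection{All Wasteful Pairs Are Top Pairs}

\begin{lemma}\label{lem:case2}
If there is a wasteful pair and every wasteful pair is a top pair, then there is a certificate.
\end{lemma}

\begin{proof}
Call the rounds up to and including the first one with a wasteful pair \emph{early}. Let $y_1$ and $y>1$ be the pieces of the first and last early rounds. Let $X$ be the base of the state following the early rounds, and let $M$ be its value. Lemma~\ref{lem:round}(c) gives
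\[
2M+y>6,\qquad\text{and hence}\qquad 2<M<5/2,
\]
since $y\le M$. Let $T$ be the first state after the early rounds that does not start a top round. Its base $M^*\ge M$ and piece $z$ satisfy $z<5-2M^*<1$. Call the rounds between the early rounds and $T$ \emph{late}. They are all top rounds.

We record four facts.
\begin{enumerate}
\item[(i)] A compound formed in an early round is worth at least $y_1+y$.
\item[(ii)] In the states after the early rounds, up to and including $T$, every half is worth less than $5-M$, and every compound was formed in an early round.
\item[(iii)] A removed pair that has only two goods is not a top pair, so it is not wasteful and weighs at most $Q$.
\item[(iv)] If $X$ exists just after an early merge, then at that moment every pair with lower half greater than $M$ has upper half less than $5-M$.
\end{enumerate}
For (iv), note that $X$ survives the round, so its pair is worth less than $5$. The upper half in question is at most the partner of $X$.

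\paragraph{The case $y_1+y\ge5-M$.}
By (i), every early compound is worth at least $5-M>5/2$. So no compound is ever a base before $T$, the half $X$ is a single good, and by (ii) all halves of $T$ are single goods.

Consider a pair removed before $T$ that contains a compound. Its lower half is at most $M^*$, by (iv) in an early round and by Lemma~\ref{lem:round}(c) in a late one. So the pair consists of a base, a piece and one more good, each worth at most $M^*$.

Put $\rho=1+z$, and take the package $(M^*,\rho)$ with $Q=3\rho$. Since $2M^*+\rho\le6$, equation~\eqref{eq:single} gives $Q\le f(6)$. Condition (C1) follows from Lemma~\ref{lem:C1} with $b^*=y$ and $z^*=z$. The pairs just described weigh at most $3\rho$, which together with (iii) gives (C2). Each pair of $T$ saves at least $2M^*-2\rho>4-2\rho=5+z-Q$, which is (C3).

\paragraph{The case $y_1+y<5-M$.}
Put $s=5-M-y$. Then $s>y_1\ge y$ and $s>5/2-y$, so $s>5/4$. Also $s<2-y/2<3/2$. Take the package $(s,\rho)$ with $\rho=6-4s\in(0,1)$, and $Q=5\rho$. Equation~\eqref{eq:single} gives $Q=f(6)$, and Lemma~\ref{lem:C1} gives (C1) with $b^*=y$ and $z^*=0$.

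Every piece is below $s$ and weighs at most $\rho$. An early compound worth less than $5-M<3$ has exactly two goods. Its base is below $5-M-y=s$, so it weighs at most $2\rho$. Since $2s>5/2$, the following holds for single goods and early compounds:
\begin{equation}\label{eq:light}
\text{value}<5/2\ \Longrightarrow\ \text{weight}\le2\rho,
\qquad
\text{value}<5-M\ \Longrightarrow\ \text{weight}\le5\rho/2.
\end{equation}
In particular, every base up to $T$ weighs at most $2\rho$, and every compound formed before $T$ weighs at most $3\rho$.

Consider a pair that contains a compound and is removed in an early round. Its other half also weighs at most $3\rho$. Otherwise that half would be a good worth more than $3s$, and the pair would be worth more than $3s+2y=15-3M-y>6$. It would then be a top pair, but a top pair contains no single half worth $5/2$ or more.

Suppose that this pair weighs more than $5\rho$. Then both halves weigh more than $2\rho$, and one weighs more than $5\rho/2$. By~\eqref{eq:light}, the lower half exceeds $M$ and the upper half is at least $5-M$. By (iv), $X$ does not exist yet, so $X$ is an early compound formed later, with base below $s$. All bases so far are therefore below $s<2$, and hence are single goods. Thus all compounds so far weigh at most $2\rho$, a contradiction.

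In a late round, the top pair consists of a piece and two halves below $5/2$, and every other pair consists of two halves below $5-M$. By~\eqref{eq:light}, each weighs at most $5\rho$. Together with (iii), this proves (C2).

Finally, every half of $T$ is worth at least $M$. It is a compound of weight at most $2\rho$ or a single good, so it saves at least $M-2\rho$. Since $2M+y>6$,
\[
\rho=4M+4y-14>2(5-2M)>5-2M+z.
\]
Hence each pair of $T$ saves at least $2M-4\rho>5+z-5\rho$, which is (C3).
\end{proof}

\subsection{Some Wasteful Pair Is Not a Top Pair}

Fix such a pair, with halves $H\ge q$, and let $\ell_0$ and $y_0>1$ be the base and piece of its round. A half worth at least $5-\ell_0$ could only be the new compound of a top round, so $H+\ell_0<5$. The merge changed this pair, so $q\le\ell_0+y_0$ by Lemma~\ref{lem:round}(b). Since $H+q>6$, we obtain
\begin{equation}\label{eq:need}
H>3,\qquad 1<\ell_0<2,\qquad 5-H-\ell_0<\min\{\ell_0-1,\,2-\ell_0\}\le1/2.
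\end{equation}

The next state is $(H,q)$-split. Let $T_0$ be the end of its sweep. If $T_0$ has an outer pair, let $L$ be the base of $T_0$. Otherwise, let $L$ be the base of the last round before $T_0$. In both cases
\[
1<\ell_0\le L<5-H<2.
\]
Every compound formed before $T_0$ is worth at least $5-H$: those formed before the sweep are worth more than $2$. It follows that $L$ and all earlier bases are single goods. Hence $L$ is a half at the start of every round before $T_0$, and every compound formed before $T_0$ consists of two goods worth at most $L$ each. Every piece in the entire run is at most $L$.

Put $\delta=5-H-L$. If $T_0$ has an outer pair, then its piece is less than $\delta$. Call a weight function \emph{$\rho$-admissible} if
\[
f(L)\le\rho\le f(1),\qquad f(L+1)\ge2\rho,\qquad Q\ge4\rho.
\]

\begin{lemma}\label{lem:admissible}
A $\rho$-admissible weight function satisfies \textup{(C1)}, and satisfies \textup{(C2)} for $T_0$. If $\rho\ge2\delta$, then the outer pairs of $T_0$ satisfy \textup{(C3)}.
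\end{lemma}

\begin{proof}
Lemma~\ref{lem:C1} gives (C1), with $b^*=L$ and $z^*=0$. Every compound formed before $T_0$, and every good worth at most $2L$, weighs at most $2\rho$. By the symmetry of $w$,
\begin{equation}\label{eq:mirror}
w(5)=Q-w(1)\le Q-\rho,\qquad w(5-L)=Q-w(L+1)\le Q-2\rho.
\end{equation}

Consider a pair with halves $p\ge p'$ just after a merge that precedes $T_0$, and let $g\le2L$ be the new compound. If $p'\le L$, then $p'$ is a single good of weight at most $\rho$. The half $p$ is a compound or a good worth less than $5$, so it weighs at most $Q-\rho$.

Now let $p'>L$. We claim that $p$ weighs at most $Q-2\rho$. This is clear if $p$ is a compound or $p\le g$. Otherwise $p$ is a single good that kept its position. Let $j$ be the position of $p'$. In the notation of Lemma~\ref{lem:round}, $L<x'_j\le x_{j-1}$. Since $L$ was a half before the merge, this forces $x_j\ge L$. The former partner of $p$ was $x_j$, so $p<5-L$, and~\eqref{eq:mirror} proves the claim.

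If $p'$ is a compound or $p'\le g$, the pair therefore weighs at most $Q$. Otherwise the merge did not change the pair, and $p'$ is a single good below $5/2$. Then the pair either has two goods worth less than $5$ in total, or weighs at most $2\rho+Q/2$. In both cases it weighs at most $Q$. This proves (C2).

Finally, consider an outer pair of $T_0$. Its lower half is a single good worth at least $L$, which saves at least $L-\rho$. Its upper half is worth at least $H$. It is a compound or a single good, and $H<5-L$, so by~\eqref{eq:mirror} it saves at least $H-(Q-2\rho)$. The total saving is at least $5-\delta+\rho-Q\ge5+\delta-Q$.
\end{proof}

The last step of the argument needs one more weight function. The computation is deferred to the appendix.

\begin{lemma}\label{lem:twopackages}
Let $L=1+\eta$ with $0<\eta<1/4$, and let $\rho=\min\{4\eta,\max\{2\eta,9\eta-1\}\}$. The packages $(L,\rho)$ and $(1-2\eta,2\eta)$ satisfy
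\[
f(1)\ge\rho,\qquad f(L+1)\ge2\rho,\qquad f(6)\ge4\rho+4\eta.
\]
\end{lemma}

\begin{lemma}\label{lem:case3}
If some wasteful pair is not a top pair, then there is a certificate.
\end{lemma}

\begin{proof}
Suppose first that all pairs of $T_0$ are outer. Take the package $(L,\rho)$ with $\rho=\min\{1,6-3L\}$, and $Q=4\rho$. By~\eqref{eq:single}, this is a $\rho$-admissible weight function. By~\eqref{eq:need}, $\delta<1/2$ and $\delta<2-L$, so $2\delta\le\rho$. Lemma~\ref{lem:admissible} gives a certificate at $T_0$.

\paragraph{Inner pairs.}
From now on, $T_0$ has an inner pair. Then $q<5/2$ and $H>7/2$. Writing $L=1+\eta$, we have
\[
0<\eta<1/2,\qquad q>6-H>2+\eta,\qquad \delta<1/2-\eta.
\]
If $T_0$ also has an outer pair, put $T_1=T_0$ and $\mu=2L$. Otherwise, let $T_1$ be the first state from $T_0$ on that does not start a top round, let $M\ge q$ be its base, and put $\mu=\max\{M,2L\}$. The piece $z$ of $T_1$ is less than $\delta$ in the first case, and less than $5-2M$ in the second. In both cases,
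\[
z<1-2\eta.
\]
All halves of $T_1$ were already present at $T_0$. Those in its inner pairs are worth more than $2+\eta$ and less than $3-\eta$.

Consider any $\rho$-admissible weight function with $f(\mu)\le2\rho$ and $Q\ge5\rho$. It has two further properties.
\begin{enumerate}
\item[(P1)] Condition (C2) holds for $T_1$. Indeed, in a round between $T_0$ and $T_1$, the top pair consists of a piece and two halves worth at most $M$, so it weighs at most $5\rho$. Every other pair consists of two halves present at $T_0$. Each of them is a good below $3$ or a compound of weight at most $2\rho$, so it weighs at most $Q/2$.
\item[(P2)] A half of $T_1$ worth $x$ saves at least $\min\{x,\mu\}-2\rho$. This is immediate for a compound, and follows from Lemma~\ref{lem:weights}(a) for a single good.
\end{enumerate}

\paragraph{The case $\eta\ge1/4$.}
Here $\mu=2L$. Take the package $(L,\rho)$ with $\rho=6-4L=2-4\eta\le1$, and $Q=5\rho$. By~\eqref{eq:single}, this is a $\rho$-admissible weight function with $f(\mu)\le2\rho$. We have $2\delta<1-2\eta\le\rho$, which settles the outer pairs. By (P2), an inner pair of $T_1$ saves at least
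\[
4+2\eta-4\rho=5+(1-2\eta)-5\rho>5+z-Q.
\]
So we have a certificate at $T_1$.

\paragraph{The case $\eta<1/4$.}
Now $2<2L\le\mu<5/2$. Take the packages $(L,1)$ and $(\mu,2)$, and
\[
Q=\max\{5,\,10-2\mu-\eta\}<6.
\]
To see that $Q\le f(6)$, let $c$ be the total cost of the packages in a cover of length $6$. If $c\le4$, they cover at most $c\mu/2$, and the whole cover costs at least $10-2\mu\ge Q$. If $c=5$, they cover at most $2\mu+L$, and the whole cover costs at least $Q$. The case $c\ge6$ is clear. The function is $1$-admissible, with $f(\mu)\le2$ and $Q\ge5$. Since $2\delta<1$, the outer pairs are again settled.

If $T_0$ has no outer pair and $M\ge2L$, then by (P2) each pair of $T_1$ saves at least $2\mu-4$. This is at least $5+z-Q$, because $z+\eta<1$. So we have a certificate at $T_1$.

In all remaining cases $\mu=2L$ and $Q\ge6-5\eta$. By (P2), every half of an inner pair of $T_1$ saves at least $\eta$, and it saves at least $2\eta$ if it is worth at least $2L$. If $T_0$ has an outer pair, then $z<1/2-\eta\le1-3\eta$. Each inner pair saves at least $2\eta\ge5+z-Q$, and we have a certificate at $T_1$.

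\paragraph{Large pieces after $T_1$.}
We are left with the case in which $T_0$ has no outer pair and $M<2L$. Call the halves of $T_1$ \emph{old}. Let $T_2$ be the first state from $T_1$ on whose piece is at most $1-3\eta$. A compound formed between $T_1$ and $T_2$ is worth more than $3-2\eta>5/2$, so it is never a base. It therefore consists of an old half and one piece. Call such a compound \emph{loaded}.

Suppose that no merge between $T_1$ and $T_2$ produces a pair of two loaded halves. We keep the same weight function and show that it gives a certificate at $T_2$. A pair of two old halves weighs at most $Q/2+Q/2$. A pair with one loaded half consists of two old halves and a piece, and it is worth less than $6-2\eta$ by Lemma~\ref{lem:round}(b). If one of its old halves is worth at least $2L$, then the pair saves at least $3\eta$ and weighs less than $6-5\eta\le Q$. Otherwise it weighs at most $2+2+1\le Q$. This proves (C2). Each pair of $T_2$ contains two old halves, so it saves at least $2\eta\ge5+(1-3\eta)-Q$. This proves (C3).

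\paragraph{A pair of two loaded halves.}
Finally, suppose that such a merge produces a pair of loaded halves $H'\ge q'>3-2\eta$. The next state is $(H',q')$-split; let $T_3$ be the end of its sweep. As $q'>5/2$, all pairs of $T_3$ are outer. The base of $T_3$ exceeds $2+\eta$. Hence each pair of $T_3$ is worth more than $5-\eta$, and the piece of $T_3$ is less than $\eta$.

Every compound formed between $T_1$ and $T_3$ is worth at least $5-H'$. On the other hand, all lower halves of $T_3$, and hence all earlier bases, are below $5-H'<2L$. So these lower halves, and all bases from $T_1$ on, are old halves worth less than $2L$.

We now switch to the packages of Lemma~\ref{lem:twopackages}, with $Q=4\rho+4\eta$. This weight function is $\rho$-admissible, with $f(\mu)=f(2L)\le2\rho$ and $Q\ge5\rho$. So (C1) holds, and (C2) holds for $T_1$ by (P1).

Every old half weighs at most $Q/2=2\rho+2\eta$, and an old half worth less than $2L$ weighs at most $2\rho$. Every piece from $T_1$ on is below $1-2\eta$ and weighs at most $2\eta$. Thus every half between $T_1$ and $T_3$ weighs at most $Q/2$, which gives (C2) for $T_3$. A pair of $T_3$ weighs at most $2\rho+Q/2=Q-2\eta$. It therefore saves more than $5+\eta-Q$, which gives (C3).
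\end{proof}

\subsection{Putting It All Together}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
If an agent with $\tau_i\le\frac56\MMS_i$ is never served, then one of Lemmas~\ref{lem:case1}, \ref{lem:case2} and~\ref{lem:case3} provides a certificate. This contradicts Proposition~\ref{prop:nocert}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run the algorithm with $\tau_i=\frac56\MMS_i$ when $\MMS_i>0$, and with $\tau_i=1$ otherwise. By Proposition~\ref{prop:main}, all agents with positive MMS are served. Lemma~\ref{lem:realize} gives the allocation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compute}]
Let $U_i$ be agent $i$'s value for all goods except her $n-1$ best. Every partition into $n$ bundles has a bundle that avoids those $n-1$ goods, so $\MMS_i\le U_i$. Her $n$th best good is worth at least $U_i/m$, so $\MMS_i\ge U_i/m$.

Start with $\tau_i=\frac56U_i$ if $U_i>0$, and with $\tau_i=1$ otherwise. Run the algorithm. If some agent $i$ with $U_i>0$ is not served, multiply $\tau_i$ by $1-\eps$ and start again. By Proposition~\ref{prop:main}, a threshold is lowered only when it exceeds $\frac56\MMS_i$. So $\tau_i\ge(1-\eps)\frac56\MMS_i$ always holds, and each threshold is lowered $O(\eps^{-1}\log m)$ times. Each run has at most $m+n$ serving and merging steps. Applying Lemma~\ref{lem:realize} to the last run gives a $(5/6-\eps)$-MMS allocation.
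\end{proof}

\paragraph{Tightness of the analysis.}
Consider two identical agents, four goods of values $5,2,2,2$, and $r$ goods of value $1/r$. The MMS is $6$. With any common threshold in $(5+1/r,\,6]$, Phase~1 serves the goods of values $5$ and $2$ together, and what remains is worth only $5$. Thus $5/6$ cannot be replaced by a larger constant in Proposition~\ref{prop:main}.

\appendix
\section{Missing Proofs}

\begin{proof}[Proof of Lemma~\ref{lem:order}]
Go through the positions in increasing order. If $j\in J_i$, let agent $i$ take her favorite remaining object. Fewer than $j$ objects have been taken, so this object is worth at least $x_{i,j}$ to her.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:weights}]
The function $u=\min\{f,Q/2\}$ is nondecreasing and subadditive, and satisfies $u(x+t)\le u(x)+t$. Since $2f(3)\ge f(6)\ge Q$, we have $u(3)=Q/2$. Hence $w$ is nondecreasing and $1$-Lipschitz, $w\ge u$, and $w(x)+w(6-x)=Q$ on $[0,6]$. For $3<x\le6$,
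\[
w(x)=\max\{Q-f(6-x),\,Q/2\}\le f(x),
\]
and for $x>6$ we have $w(x)=Q\le f(x)$. This proves (a) and (b).

For (c), if $w(b)\ge Q/2$ the claim is clear. Otherwise $w(b)=f(b)$, and $w(a)\le f(2b)\le2f(b)$.

For (d), suppose first that the set has a good $x>3$. If $x\ge6$ we are done. Otherwise the other goods weigh at least $u(6-x)=Q-w(x)$, by the subadditivity of $u$. Now suppose that all goods are worth at most $3$. If one of them weighs $Q/2$, then the others weigh at least $u(3)=Q/2$. If none does, then $w=f$ on all of them, and they weigh at least $f(6)\ge Q$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:twopackages}]
Explicitly, $\rho=2\eta$ for $\eta\le1/7$, $\rho=9\eta-1$ for $1/7\le\eta\le1/5$, and $\rho=4\eta$ for $\eta\ge1/5$. Call $(L,\rho)$ the large package and $(1-2\eta,2\eta)$ the small one, and put $\kappa=2\eta/(1-2\eta)<1$. Without large packages, covering length $x$ costs at least $\kappa x$, and at least $\min\{x,2\eta\}$.

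\emph{Length $1$.} A cover with a large package costs at least $\rho$. Otherwise, with zero, one, or at least two small packages, it costs at least $1$, $4\eta$, or $4\eta$, respectively. Hence $f(1)\ge\rho$.

\emph{Length $L+1=2+\eta$.} A cover with a large package costs at least $\rho+f(1)\ge2\rho$. Otherwise, with at most two small packages it costs at least $9\eta$, and with at least four it costs at least $8\eta$. Both bounds are at least $2\rho$. With exactly three, it costs $\max\{6\eta,13\eta-1\}$. In the three ranges of $\eta$, this is at least $2\rho$ because, respectively,
\[
6\eta\ge4\eta,\qquad 13\eta-1\ge18\eta-2,\qquad 13\eta-1\ge8\eta.
\]

\emph{Length $6$.} Let the cover use $j$ large packages. If $j\ge6$, it costs at least $6\rho\ge4\rho+4\eta$. If $j=5$, it costs at least $5\rho+\min\{2\eta,(1-5\eta)^+\}$, which is at least $4\rho+4\eta$ in each of the three ranges.

For $j\le4$, we use $\rho\le\kappa L$. This is clear in the first range. In the second it is equivalent to $(1-4\eta)(1-5\eta)\ge0$, and in the third to $\eta\ge1/5$. The cover therefore costs at least
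\[
j\rho+\kappa(6-jL)\ge4\rho+\kappa(6-4L)=4\rho+4\eta.\qedhere
\]
\end{proof}

\end{document}
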